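\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\sd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Partial regularity of nonlocal harmonic maps without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove partial regularity for stationary harmonic maps into spheres associated with translation-invariant nonlocal energies of order $2s$, for which no monotonicity formula is available. Under a rank condition on the symbol, small energy on a single ball implies H\"older continuity, and the singular set is $\mathcal H^{n-2s}$-null. The condition holds for every homogeneous $C^1$ kernel with $s\ge1/2$, including the borderline case of anisotropic half-harmonic maps. It also holds for radial kernels when $s\ge1/2$ and $n\ge3$. Monotonicity is replaced by an $L\log L$ inequality for the distribution of the energy over positions and scales. For $s>1/2$ we obtain strong compactness as well. In contrast, for every $s<1/2$ we construct a smooth radial kernel for which both the small energy estimate and compactness fail. This disproves the general form of a conjecture of Kim, Nowak and Sire.
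\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper, we show that the partial regularity theorem for stationary fractional harmonic maps into spheres holds for large classes of energies that have no known monotonicity formula. We also show that it cannot be extended, with its estimate, to all translation-invariant energies.

\subsection*{The setup}
Let $s\in(0,1)$, $n>2s$ and $N\ge2$. We consider the operator
\[
\cL u(x):=\mathrm{p.v.}\int_{\R^n}(u(x)-u(y))K(x-y)\,dy,\qquad K(z):=\frac{a(z)}{|z|^{n+2s}},
\]
where $a\in C^1(\R^n\setminus\{0\})$ satisfies
\begin{equation}\label{cond.a}
\Lambda^{-1}\le a(z)=a(-z)\le\Lambda,\qquad |z||\nabla a(z)|\le\Lambda .
\end{equation}
The bound on $\nabla a$ makes the energy differentiable under deformations of the domain. We write
\[
\langle\cL u,\phi\rangle:=\frac12\iint(u(x)-u(y))\cdot(\phi(x)-\phi(y))K(x-y)\,dx\,dy .
\]
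The energy density and the rescaled energy of $u$ are
\[
e(x)=e[u](x):=\int_{\R^n}|u(x+z)-u(x)|^2K(z)\,dz,\qquad \Theta(x,r):=r^{2s-n}\int_{B_r(x)}e .
\]

\begin{definition}
Let $\Omega\subset\R^n$ be open and let $u:\R^n\to\Sp^{N-1}$ be measurable with $e\in L^1_{\rm loc}(\Omega)$. We call $u$ \emph{weakly harmonic} in $\Omega$ if
\begin{equation}\label{eq.main}
\langle\cL u,\phi\rangle=\frac12\int e\,u\cdot\phi
\end{equation}
for all bounded $\phi\in H^s(\R^n;\R^N)$ with compact support in $\Omega$. We call $u$ \emph{stationary} in $\Omega$ if
\begin{equation}\label{eq.stat}
\iint|u(x)-u(y)|^2\Big[K(x-y)\big(\dv X(x)+\dv X(y)\big)+\nabla K(x-y)\cdot(X(x)-X(y))\Big]dx\,dy=0
\end{equation}
for all $X\in C_c^\infty(\Omega;\R^n)$. If both conditions hold, $u$ is a \emph{stationary harmonic map}.
\end{definition}

These conditions say that the energy is critical under variations of the target and of the domain, respectively. For $\phi=\zeta u$ with scalar $\zeta$, the identity \eqref{eq.main} follows from $|u|=1$ alone. Thus it is enough to check \eqref{eq.main} for $\phi$ tangent to the sphere.

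For $a\equiv1$, these maps were introduced by Da Lio and Rivi\`ere \cite{DLR} when $n=1$ and $s=1/2$. The analogue of Evans's partial regularity theorem \cite{Eva} was proved by Millot and Sire \cite{MS} for $s=1/2$, and by Millot, Pegon and Schikorra \cite{MPS} for all $s$. The latter paper also proves strong compactness for $s\ne1/2$, by an argument from \cite{MSW}. All of these results in dimension $n>2s$ rest on the monotonicity formula for the extension of Caffarelli and Silvestre \cite{CS}.

For general $a$ this tool is missing. Kim, Nowak and Sire \cite{KNS} proved regularity for measurable $a$, assuming that $\Theta$ is small on \emph{every} subball of a given ball. That assumption cannot be verified at almost every point by a covering argument, and so it does not give partial regularity. They note that it may not be optimal. In \cite[Section 5]{KNS} they also conjecture that strong compactness persists for their general operators.

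\subsection*{The results}
Our hypothesis involves only the symbol $m(\xi):=\int(1-\cos\xi\cdot z)K(z)\,dz$, which is $C^1$ away from the origin. We set
\[
P(\xi):=I-\frac{\xi\otimes\nabla m(\xi)}{m(\xi)},\qquad
\cP:=\overline{\operatorname{conv}}\{P(\xi):\xi\ne0\},\qquad
\sd:=\max_{P\in\cP}\dim\ker P .
\]
For $a\equiv1$, the set $\cP$ consists of the matrices $I-2sA$ with $A$ symmetric, $A\ge0$ and $\tr A=1$. Hence $\sd=0$ for $s<1/2$ and $\sd=1$ for $s\ge1/2$. Unless stated otherwise, constants depend only on $n,s,N,\Lambda$ and $\cP$.

\subsection{Main results under the rank condition}
Our first result requires smallness on one ball only.

\begin{theorem}\label{thm.reg}
Assume $\sd\le2s$. There are $\epsilon,\alpha>0$ and $C$ such that the following holds. If $u$ is a stationary harmonic map in $B_R(x_0)$ and $\Theta(x_0,R)\le\epsilon$, then
\begin{equation}\label{est.main}
\Theta(x,r)\le C\Big(\frac rR\Big)^{2\alpha}\Theta(x_0,R)\qquad\text{and}\qquad
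R^{\alpha}[u]_{C^\alpha(B_{R/2}(x_0))}\le C\,\Theta(x_0,R)^{1/2}
\end{equation}
for all $x\in B_{R/2}(x_0)$ and $r\le R/2$. Consequently, every stationary harmonic map in $\Omega$ is locally H\"older continuous outside a relatively closed set $\Sigma\subset\Omega$ with $\mathcal H^{n-2s}(\Sigma)=0$.
\end{theorem}

In particular, the smallness assumption of \cite{KNS} holds near every point of $\Omega\setminus\Sigma$. When the inequality between $\sd$ and $2s$ is strict, energy cannot concentrate at all.

\begin{theorem}\label{thm.comp}
Assume $\sd<2s$. Let $u_k$ be stationary harmonic maps in $\Omega$ with $\sup_k\int_\Omega e[u_k]<\infty$ and $u_k\to u$ a.e.\ in $\R^n$. Then $\int_{\Omega'}e[u_k-u]\to0$ for every $\Omega'\Subset\Omega$, and $u$ is a stationary harmonic map in $\Omega$.
\end{theorem}

Both theorems come from the following substitute for monotonicity. We fix $\beta:=\frac12\min\{s,1-s\}$ and split the energy density according to scales:
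\begin{equation}\label{def.et}
e_t(x):=\int_{\R^n}|u(x+z)-u(x)|^2K(z)W\Big(\frac t{|z|}\Big)dz,\qquad W(y):=\frac{\beta y^\beta}{(1+y^\beta)^2}.
\end{equation}
Then $e=\int_0^\infty e_t\frac{dt}t$. We write $\bar e_t(x):=\fint_{B_{2t}(x)}e_t$.

\begin{theorem}\label{thm.ent}
Assume $\sd\le1$. Let $u$ be stationary in $B_4$ with $E:=\int_{B_4}e\in(0,\infty)$. Then
\[
\int_0^1\int_{B_2}\bar e_t\,\log\Big(2+\frac{t^{\sd}\,\bar e_t}{E}\Big)dx\,\frac{dt}t\le CE .
\]
\end{theorem}

A monotonicity formula would bound $t^{2s}\bar e_t/E$ at every point. When $\sd\le 2s$, Theorem \ref{thm.ent} says only that little energy sits at the positions and scales where this ratio is large. We show that this is enough.

\subsection{Applications to homogeneous and radial kernels}
The rank condition requires no closeness to the fractional Laplacian.

\begin{theorem}\label{thm.ker}
Let $s\ge1/2$. Suppose that $a$ is homogeneous of degree zero, or that $a$ is radial and $n\ge3$. Then $\sd\le1$. Hence the conclusions of Theorem \ref{thm.reg} hold, and those of Theorem \ref{thm.comp} hold if $s>1/2$.

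Moreover, for every $s\in(0,1)$, the number $\sd$ does not increase under perturbations of $a$ that are sufficiently small in the norm $\sup(|a|+|z||\nabla a|)$.
\end{theorem}

The case $s=1/2$ is the most delicate one. It gives Evans's theorem for anisotropic half-harmonic maps. Here $\sd=2s$ and compactness is false: for homogeneous $a$, the stationary harmonic maps $(kx_1-i)/(kx_1+i)$ concentrate energy on a hyperplane. No loss of a power of the scale can then be afforded in Theorem \ref{thm.ent}.

\subsection{Failure of regularity estimates and compactness}
Some condition on the kernel is necessary.

\begin{theorem}\label{thm.ex}
Let $s<1/2$ and $n\ge1$. There is a radial function $a\in C^\infty(\R^n\setminus\{0\})$, satisfying \eqref{cond.a} for some $\Lambda$, with the following property. For every $\delta>0$ there are $\gamma\in(0,\delta]$ and stationary harmonic maps $u_j:\R^n\to\Sp^1\subset\Sp^{N-1}$ such that
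\begin{enumerate}
\item $u_j$ converges a.e.\ to a constant, while $e[u_j]\,dx\rightharpoonup\gamma\,dx$ as measures;
\item on any given ball, the essential oscillation of $u_j$ is at least $1$ for all large $j$.
\end{enumerate}
\end{theorem}

Thus the conjecture of \cite{KNS} fails in general, and their smallness assumption cannot in general be reduced to one scale. For $n\ge3$ we obtain a complete picture for radial kernels. The estimate \eqref{est.main} holds for all of them if and only if $s\ge1/2$, and compactness holds for all of them if and only if $s>1/2$.

\begin{remark}
Theorem \ref{thm.ex} concerns the estimate \eqref{est.main} and compactness. It does not produce a large singular set. We do not decide whether the rank condition can be dropped when $s\ge1/2$.
\end{remark}

\begin{remark}
Rank conditions are known to govern the concentration of divergence-free measures \cite{ADHR}. For $s=1/2$ and homogeneous $a$, the condition $\sd\le1$ corresponds to the rank part of the atomic condition of \cite{DDG}. The works closest to Theorem \ref{thm.ent} are those of Gennaioli and Rindler \cite{GR}, who study concentrations through the heat flow, and of De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. The latter obtain scale-invariant bounds on thin sets and the anisotropic Michael--Simon inequality; see also \cite{FT}. The use of a Bellman function along a martingale is in the spirit of \cite{ASW}. We use no result from these papers. The stress tensor of a nonlocal energy has no pointwise sign or rank structure, and the rank condition becomes visible only after averaging, with an error at every scale.
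\end{remark}

\section{Preliminaries}
If $u$ is a stationary harmonic map for $a$, then $u(x_0+r\,\cdot)$ is one for $a(r\,\cdot)$. This coefficient has the same $\Lambda$ and the same set $\cP$, so we rescale freely. We use the conventions $(v\otimes w)_{ij}=v_iw_j$, $(DX)_{ij}=\partial_jX_i$ and $(\dv S)_i=\sum_j\partial_jS_{ij}$.

\subsection{The symbol}
Let $M(z):=2K(z)I+\nabla K(z)\otimes z$. This matrix is even in $z$ and satisfies $|M|\le CK$. For invertible $A$ we have
\[
\int(1-\cos\xi\cdot z)K(Az)\,dz=|\det A|^{-1}m(A^{-T}\xi).
\]
The left-hand side is $C^1$ in $A$. Hence $m\in C^1(\R^n\setminus\{0\})$, and differentiation at $A=I$ gives
\begin{equation}\label{symb}
\int(1-\cos\xi\cdot z)M(z)\,dz=m(\xi)P(\xi).
\end{equation}
In particular, $\cP$ is compact. Consider the closed convex cone $\cK:=\{(\lambda,\lambda P):\lambda\ge0,\ P\in\cP\}$. By Plancherel's theorem and \eqref{symb},
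\begin{equation}\label{planch}
\iint|f(x)-f(y)|^2\,(K,M)(x-y)\,dx\,dy\in\cK\qquad\text{for all }f\in H^s(\R^n;\R^N).
\end{equation}

\subsection{Basic inequalities}
The weight in \eqref{def.et} is comparable to $\min\{y,1/y\}^\beta$ and satisfies $|yW'(y)|\le\beta W(y)$. Therefore
\begin{equation}\label{slow}
|t\partial_te_t|\le\beta e_t,\qquad (r/t)^\beta e_t\le e_r\le(t/r)^\beta e_t\quad\text{for }r\le t .
\end{equation}
In the rest of this section, $B=B_t(x_0)$ and $2B=B_{2t}(x_0)\Subset\Omega$. We write
\[
\cD:=\int_{2B}e_t,
\]
and we let $c$ be a unit vector closest to the mean value $(u)_{2B}$. Then $|u-c|\le2|u-(u)_{2B}|$.

\begin{lemma}\label{lem.basic}
We have
\begin{align}
t^{-2s}\int_{2B}|u-c|^2&\le C\cD,\label{b1}\\
\int_{2B}\int_{\R^n}|u(x)-c|\,|u(x)-u(y)|\min\Big\{\frac{|x-y|}t,1\Big\}K(x-y)\,dy\,dx&\le C\cD,\label{b2}\\
\int_{2B}\int_{\R^n}|u(x)-u(y)|^2\min\Big\{\frac{|x-y|}t,\frac t{|x-y|}\Big\}K(x-y)\,dy\,dx&\le C\cD.\label{b3}
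\end{align}
\end{lemma}

\begin{proof}
For $|z|\le4t$ we have $K(z)W(t/|z|)\ge C^{-1}t^{-n-2s}$, which gives \eqref{b1}. Since $\beta<\min\{2s,2-2s\}$,
\[
\int\min\{|z|/t,1\}^2\frac{K(z)}{W(t/|z|)}\,dz\le Ct^{-2s}.
\]
By the Cauchy--Schwarz inequality, the inner integral in \eqref{b2} is thus at most $Ct^{-s}|u(x)-c|e_t(x)^{1/2}$. Now \eqref{b2} follows from \eqref{b1}. Finally, \eqref{b3} holds because $\beta\le1$.
\end{proof}

Next, we estimate long-range interactions against functions of mean zero.

\begin{lemma}\label{lem.far}
Let $F$ be a continuous, possibly vector-valued function on $\Sp^{N-1}\times\Sp^{N-1}$ such that
\begin{equation}\label{cond.F}
|F(c,q)|\le C|q-c|^2,\qquad |F(p,q)-F(c,q)|\le C|p-c|\big(|p-c|+|p-q|\big).
\end{equation}
If $|\varphi|\le1$ and $\int_B\varphi=0$, then
\[
\Big|\int_B\int_{\R^n\setminus2B}F(u(x),u(y))\varphi(x)K(x-y)\,dy\,dx\Big|\le C\cD .
\]
\end{lemma}

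\begin{proof}
Since $\varphi$ has mean zero, we may subtract $F(c,u(y))\varphi(x)K(x_0-y)$ from the integrand. For $x\in B$ and $y\notin2B$ we have $|x-y|\ge t$ and $|K(x-y)-K(x_0-y)|\le Ct|x-y|^{-1}K(x-y)$. With $p=u(x)$ and $q=u(y)$, the new integrand is therefore bounded by
\[
C\Big(|p-c|^2+|p-c||p-q|+|p-q|^2\frac t{|x-y|}\Big)K(x-y).
\]
We conclude by Lemma \ref{lem.basic}.
\end{proof}

\subsection{Div-curl lemma}
The conservation laws of sphere-valued maps go back to H\'elein \cite{Hel} and, in the nonlocal case, to Mazowiecka and Schikorra \cite{MaS}. We use them to show that the component of $\cL u$ at scale $t$ is controlled by the energy at the same scale.

\begin{lemma}\label{lem.divcurl}
Let $u$ be weakly harmonic in $\Omega$. Let $\varphi\in C_c^\infty(B)$ be scalar, with $|\varphi|+t|\nabla\varphi|\le1$ and $\int\varphi=0$. Then $|\langle\cL u,\varphi\rangle|\le C\cD$.
\end{lemma}

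\begin{proof}
Testing \eqref{eq.main} with $\varphi Au$, where $A$ is an antisymmetric matrix, gives
\begin{equation}\label{cons}
\iint\big(u(x)\cdot Au(y)\big)(\varphi(x)-\varphi(y))K(x-y)\,dx\,dy=0 .
\end{equation}
For unit vectors $p,q$ we have
\[
p-q=\big[(c\cdot q)p-(c\cdot p)q\big]+F(p,q),\qquad F(p,q):=\tfrac12\big(|q-c|^2p-|p-c|^2q\big).
\]
Each component of the bracket has the form $p\cdot Aq$ with $A$ antisymmetric. Since $F(p,q)=-F(q,p)$, we obtain from \eqref{cons} that $\langle\cL u,\varphi\rangle=I+J$, where
\begin{align*}
I&:=\frac12\iint_{2B\times2B}F(u(x),u(y))(\varphi(x)-\varphi(y))K(x-y)\,dx\,dy,\\
J&:=\int_B\int_{\R^n\setminus2B}F(u(x),u(y))\varphi(x)K(x-y)\,dy\,dx .
\end{align*}
Writing $2F(p,q)=(|q-c|^2-|p-c|^2)p+|p-c|^2(p-q)$, we see that
\[
|F(p,q)|\le C(|p-c|+|q-c|)|p-q| .
\]
Hence $|I|\le C\cD$ by \eqref{b2} and symmetry. Moreover, $2F(c,q)=|q-c|^2c$ and
\[
2F(p,q)-2F(c,q)=|q-c|^2(p-c)-|p-c|^2q .
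\]
Thus \eqref{cond.F} holds, and $|J|\le C\cD$ by Lemma \ref{lem.far}.
\end{proof}

\subsection{The stress tensor}
Let $T_t$ be defined like $e_t$, with $M$ in place of $K$, so that $|T_t|\le Ce_t$. We set
\[
(e_{<t},T_{<t}):=\int_0^t(e_r,T_r)\frac{dr}r .
\]
This amounts to replacing $W$ by $W_0(y):=y^\beta/(1+y^\beta)$. For $x\in B$ and $y\in\R^n$ we have
\begin{equation}\label{cutoff}
\big|\one_{2B}(y)-W_0(t/|x-y|)\big|\le CW(t/|x-y|).
\end{equation}
The next lemma says that, at scale $t$, the tensor $T_{<t}$ is almost in the cone and almost divergence-free.

\begin{lemma}\label{lem.stress}
{\rm(a)} If $\phi\in C_c^\infty(B)$ and $|\phi|+t|\nabla\phi|\le1$, then
\[
\dist\Big(\int\phi^2\,(e_{<t},T_{<t}),\,\cK\Big)\le C\cD .
\]
{\rm(b)} If $u$ is stationary in $\Omega$, $X\in C_c^\infty(B;\R^n)$ and $|X|+t|DX|+t^2|D^2X|\le1$, then
\[
\Big|\int T_{<t}:DX\Big|\le Ct^{-1}\cD .
\]
\end{lemma}

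\begin{proof}
(a) We apply \eqref{planch} to $f=\phi(u-c)$. The pairs outside $2B\times2B$ contribute at most $Ct^{-2s}\int_B|u-c|^2\le C\cD$. On $2B\times2B$ we write
\[
f(x)-f(y)=\phi(x)(u(x)-u(y))+(\phi(x)-\phi(y))(u(y)-c).
\]
Thus $|f(x)-f(y)|^2$ differs from $\phi(x)^2|u(x)-u(y)|^2$ by at most
\[
2|u(y)-c|\,|u(x)-u(y)|\frac{|x-y|}t+|u(y)-c|^2\frac{|x-y|^2}{t^2}.
\]
By \eqref{b1} and \eqref{b2}, this error contributes at most $C\cD$. Finally, \eqref{cutoff} allows us to replace $\one_{2B}(y)$ by $W_0(t/|x-y|)$ at the cost $C\cD$.

(b) We split the integral in \eqref{eq.stat} as $I+J$, where $I$ is the part over $2B\times2B$. On this set, Taylor's formula shows that the bracket in \eqref{eq.stat} equals
\[
M(x-y):DX(x)+O\big(t^{-2}|x-y|K(x-y)\big).
\]
Hence $|I-\int T_{<t}:DX|\le Ct^{-1}\cD$ by \eqref{b3} and \eqref{cutoff}. By symmetry,
\[
J=2\int_B\int_{\R^n\setminus2B}|u(x)-u(y)|^2\big[K(x-y)\dv X(x)+\nabla K(x-y)\cdot X(x)\big]dy\,dx .
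\]
For the first term we use Lemma \ref{lem.far} with $F(p,q)=|p-q|^2$ and $\varphi$ a multiple of $t\dv X$. For the second we use $|\nabla K(z)|\le CK(z)/|z|$ and \eqref{b3}. This gives $|J|\le Ct^{-1}\cD$. Since $I+J=0$, the proof is complete.
\end{proof}

\section{Entropy estimates}
In this section we prove Theorem \ref{thm.ent}, whose hypotheses are assumed throughout. Let
\[
G_t(x):=(2\pi t^2)^{-n/2}\exp\Big(-\frac{|x|^2}{2t^2}\Big),\qquad \Box:=t\partial_t-t^2\Delta,
\]
so that $\Box G_t=0$. Let $\omega$ be the multiple of $(1+|x|^2)^{-n/2-1/4}$ with integral one, and put $\omega_t:=t^{-n}\omega(\cdot/t)$. We define functions of $(x,t)$ by
\[
(\rho,S):=G_t*\int_0^t\omega_r*\big(\one_{B_4}(e_r,T_r)\big)\frac{dr}r,\qquad \sigma:=G_t*\omega_t*(\one_{B_4}e_t).
\]
They are smooth in $x$ and $C^1$ in $t$, and $\rho,\sigma>0$. The slow decay of $\omega$ will make $\sigma$ dominate all the errors in Lemma \ref{lem.stress}.

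The kernel $\tilde\omega:=G_1*\omega$ is comparable to $\omega$ and satisfies $(1+|x|)|\nabla\tilde\omega|+|D^2\tilde\omega|\le C\tilde\omega$. Also, $\omega_r\ge C^{-1}\omega_t$ for $t/2\le r\le t$. Together with \eqref{slow}, this shows that $\sigma$ is comparable to $\omega_t*(\one_{B_4}e_t)$ and that
\begin{equation}\label{prop1}
\Box\rho=\sigma,\qquad |\Box S|+|\Box\sigma|+t|\nabla\sigma|\le C\sigma,\qquad |S|+\sigma\le C\rho .
\end{equation}
Moreover,
\begin{equation}\label{prop2}
\int_0^\infty\!\!\int\sigma\,dx\frac{dt}t=E,\qquad \int\big(\rho+t|\nabla\rho|+t|\nabla S|\big)dx\le CE,\qquad \rho\le CEt^{-n}.
\end{equation}
Since $\rho(\cdot,t)$ is the convolution of $G_t$ with a nonnegative function, $e^{|x|^2/2t^2}\rho$ is log-convex in $x$ by H\"older's inequality. This is the matrix Harnack inequality \cite{Ham}:
\begin{equation}\label{LY}
-t^2D^2\log\rho\le I .
\end{equation}

\begin{lemma}\label{lem.smooth}
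For $x\in B_3$ and $0<t\le1/10$, we have
\[
\dist((\rho,S),\cK)+t|\dv S|\le C(\sigma+tE).
\]
\end{lemma}

\begin{proof}
We first claim that, for $r\le t$,
\begin{equation}\label{moll}
|G_t*\omega_r-G_t|+t|\nabla(G_t*\omega_r-G_t)|\le C(r/t)^{1/2}\omega_t .
\end{equation}
By scaling we may take $t=1$. For $|y|\le1$, we use $|G_1(x-y)-G_1(x)|\le C|y|\omega(x)$ and $\omega_r(y)\le Cr^{1/2}|y|^{-n-1/2}$. For $|y|\ge1$, we use $\omega_r(y)\le Cr^{1/2}\omega(y)$. Integration in $y$ gives the first bound, and the gradient is treated in the same way.

By \eqref{slow}, \eqref{moll} and $\beta<1/2$, the pair $(\rho,S)$ differs from
\[
(\tilde\rho,\tilde S):=G_t*\big(\one_{B_4}(e_{<t},T_{<t})\big)
\]
by at most $C\sigma$, and the gradients differ by at most $C\sigma/t$. It therefore suffices to consider $(\tilde\rho,\tilde S)$.

Choose $\eta_k\in C_c^\infty(B_t(x_k))$ with $\sum_k\eta_k^2=1$ and $t|\nabla\eta_k|+t^2|D^2\eta_k|\le C$, such that the balls $B_{2t}(x_k)$ have bounded overlap. Fix $x\in B_3$ and put
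\[
\phi_k:=\eta_k\,G_t(x-\cdot)^{1/2},\qquad \gamma_k:=\inf_{B_{2t}(x_k)}\omega_t(x-\cdot).
\]
Then $\sum_k\phi_k^2=G_t(x-\cdot)$ and $|\phi_k|+t|\nabla\phi_k|+t^2|D^2\phi_k|\le C\gamma_k^{1/2}$.

If $B_{2t}(x_k)\Subset B_4$, we apply Lemma \ref{lem.stress} to $\phi_k$ and to $X=\phi_k^2\mathbf e_i$, where $\mathbf e_i$ is a coordinate vector. The distance to a convex cone is subadditive, so these indices contribute at most
\[
C\sum_k\gamma_k\int_{B_{2t}(x_k)}e_t\le C\omega_t*(\one_{B_4}e_t)(x)\le C\sigma(x,t).
\]
For the other indices, $\phi_k$ is supported at distance at least $1/2$ from $x$. Hence $\phi_k^2+t|\nabla\phi_k^2|\le Ct$, and these indices contribute at most $CtE$.
\end{proof}

We now set
\[
P:=\frac S\rho,\qquad \tau:=\frac\sigma\rho,\qquad V:=(P,\tau),\qquad Z:=t|\nabla V|+\tau+t,\qquad \ell:=\log\frac{t^{\sd}\rho}E .
\]
By \eqref{prop1} and \eqref{prop2}, $V$ is bounded and $\int\rho|\nabla V|\,dx\le CE/t$. We fix $\zeta\in C_c^\infty(B_3;[0,1])$ with $\zeta=1$ on $B_2$.

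\begin{lemma}\label{lem.var}
We have $\displaystyle\int_0^1\int\zeta\rho Z^2\,dx\frac{dt}t\le CE$.
\end{lemma}

\begin{proof}
A direct computation and \eqref{prop1} give
\[
\Box(\rho|V|^2)+2t^2\rho|\nabla V|^2=2V\cdot\Box(S,\sigma)-|V|^2\Box\rho\le C\sigma .
\]
We multiply by $\zeta$ and integrate over $\R^n\times(t_1,1)$ with respect to $dx\,dt/t$. By \eqref{prop2}, the boundary terms and the term containing $t^2\Delta\zeta$ are bounded by $CE$. Letting $t_1\to0$, we obtain the estimate for $t|\nabla V|$. The other two terms are controlled by $\rho\tau^2\le C\sigma$ and \eqref{prop2}.
\end{proof}

We next use the rank condition. If $\sd=1$, the singular matrices in $\cP$ form a compact set and have rank $n-1$. They therefore have an open neighbourhood $\cU$ in which the least eigenvalue of $P^TP$ is simple and the other eigenvalues are at least $C^{-1}$. Let $\nu=\nu(P)$ be a unit eigenvector for the least eigenvalue. It is locally smooth and determined up to sign, and
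\begin{equation}\label{perp}
|\eta-(\nu\cdot\eta)\nu|\le C|P\eta|\qquad\text{for }P\in\cU,\ \eta\in\R^n .
\end{equation}
Choose $\chi\in C_c^\infty(\cU;[0,1])$ equal to $1$ on a smaller open neighbourhood $\cU'$ of the singular matrices in $\cP$. If $\sd=0$, we take $\cU=\cU'=\emptyset$ and $\chi=0$. In both cases, compactness gives $\delta_0>0$ such that
\begin{equation}\label{inv}
|\eta|\le C|P\eta|\qquad\text{if }\dist(P,\cP)\le\delta_0\text{ and }P\notin\cU' .
\end{equation}
From now on $\chi$ and $\nu$ are evaluated at $P(x,t)$. The matrix field
\[
Q:=\chi\,\nu\otimes\nu
\]
is smooth in $x$ and nonnegative, and $\tr Q\le\sd$.

\begin{lemma}\label{lem.dir}
There is $t_0\in(0,1/10]$ such that, at all points of $B_3\times(0,t_0]$ where $\ell\ge0$,
\[
t|\nabla\ell|\le CZ\quad\text{if }P\notin\cU',\qquad\qquad t|\nabla\ell-(\nu\cdot\nabla\ell)\nu|\le CZ\quad\text{if }P\in\cU .
\]
\end{lemma}

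\begin{proof}
At such points $\rho\ge E$. Since $\dv S=\rho(P\nabla\ell+\dv P)$, Lemma \ref{lem.smooth} gives
\[
\dist(P,\cP)\le C(\tau+t),\qquad t|P\nabla\ell|\le CZ .
\]
Choose $t_0$ so small that $\dist(P,\cP)\le\delta_0$ whenever $\tau,t\le t_0$. If $\tau\le t_0$, the claim follows from \eqref{perp} and \eqref{inv}. If $\tau>t_0$, we write $\nabla\ell=\nabla\sigma/\sigma-\nabla\tau/\tau$. Then \eqref{prop1} yields $t|\nabla\ell|\le C+Ct|\nabla\tau|\le CZ$.
\end{proof}

Fix a smooth nondecreasing function $h$ with $h=0$ on $(-\infty,0]$ and $h=1$ on $[1,\infty)$. Put $g:=h+h'\ge0$ and $\psi(y):=\int_0^yg$. Then $g$ and $g'$ are bounded and vanish on $(-\infty,0]$. Also $\psi\ge0$ and $|\psi(y)-y_+|\le1$. Below, these functions are evaluated at $\ell$. The following estimate is the key step. It is important that the first term on its right-hand side has coefficient exactly $\sd$.

\begin{lemma}\label{lem.fisher}
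For $0<t\le t_0$, we have
\[
t^2\int\zeta\rho(g+g')|\nabla\ell|^2\,dx\le\sd\int\zeta\rho g\,dx+C\int\zeta\rho Z^2\,dx+CtE .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem.dir}, we have $0\le t^2(|\nabla\ell|^2-Q\nabla\ell\cdot\nabla\ell)\le CZ^2$ wherever $\zeta(g+g')\ne0$. We may therefore replace $|\nabla\ell|^2$ by $Q\nabla\ell\cdot\nabla\ell$. This completes the proof if $\sd=0$.

Let $H:=\rho h(\ell)$, so that $0\le H\le\rho$ and $\nabla H=\rho g\nabla\ell$. By \eqref{LY}, $-t^2Q:D^2\ell\le\sd$. Multiplying by $\zeta\rho g$ and integrating by parts, we get
\[
t^2\int\zeta\rho(g+g')Q\nabla\ell\cdot\nabla\ell\le\sd\int\zeta\rho g-t^2\int Q\nabla\zeta\cdot\nabla H-t^2\int\zeta\dv Q\cdot\nabla H .
\]
The middle term on the right is at most $Ct^2\int|\nabla\rho|\le CtE$. To estimate the last one, we write
\[
\dv Q=2\chi(\nu\cdot\nabla)\nu+(\nu\cdot\nabla\chi)\nu+\chi Y,\qquad Y:=\nu\dv\nu-(\nu\cdot\nabla)\nu .
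\]
None of these expressions depends on the sign of $\nu$. Let $I_1,I_2,I_3$ be the corresponding three parts of $t^2\int\zeta\dv Q\cdot\nabla H$. On the support of $\chi$ we have $|\nabla\nu|+|\nabla\chi|\le C|\nabla V|$.

\textbf{Estimate of $I_1$ and $I_2$.} The vector $(\nu\cdot\nabla)\nu$ is orthogonal to $\nu$, and $\nabla\chi$ vanishes where $P\in\cU'$. Hence Lemma \ref{lem.dir} gives $|I_1|+|I_2|\le C\int\zeta\rho Z^2$.

\textbf{Estimate of $I_3$.} The second derivatives of $\nu$ cancel in
\[
\dv Y=(\dv\nu)^2-\tr\big((D\nu)^2\big).
\]
Another integration by parts therefore yields
\[
|I_3|=t^2\Big|\int H\dv(\zeta\chi Y)\Big|\le Ct^2\int\zeta\rho|\nabla V|^2+Ct^2\int\rho|\nabla V|\le C\int\zeta\rho Z^2+CtE .
\]
Combining these estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ent}]
Let $\Phi:=\rho\psi(\ell)\ge0$. By \eqref{prop2}, $\int\Phi\,dx\le CE\log(2/t)$ for $t\le1$. Using $\Box\rho=\sigma$, we compute
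\[
\Box\Phi=(\psi+g)\sigma+\sd\rho g-t^2\rho(g+g')|\nabla\ell|^2 .
\]
We multiply by $\zeta$ and apply Lemma \ref{lem.fisher}. For $t\le t_0$ this gives
\[
\int\zeta\psi\sigma\le t\frac d{dt}\int\zeta\Phi+Ct^2E\log\frac2t+C\int\zeta\rho Z^2+CtE .
\]
We integrate over $(t_1,t_0)$ with respect to $dt/t$, discard the nonpositive boundary term at $t_1$, and let $t_1\to0$. By Lemma \ref{lem.var},
\[
\int_0^{t_0}\int_{B_2}\sigma\psi(\ell)\,dx\frac{dt}t\le CE .
\]
For $x\in B_2$ and $t\le1$ we have $\bar e_t\le C\sigma\le C\rho$, and so $\log(2+t^{\sd}\bar e_t/E)\le C+\psi(\ell)$. For $t_0\le t\le1$, the function $\psi(\ell)$ is bounded. The theorem now follows from \eqref{prop2}.
\end{proof}

\section{Decay estimates}
In this section we assume $\sd\le2s$ and prove Theorems \ref{thm.reg} and \ref{thm.comp}.

Fix a real radial function $\varphi\in C_c^\infty(B_1)$ with mean zero and $\int_0^\infty\hat\varphi(t\xi)^2\frac{dt}t=1$ for $\xi\ne0$. Put $\varphi_t:=t^{-n}\varphi(\cdot/t)$. Let $\Psi_r$ be the operator with Fourier multiplier $\int_r^\infty\hat\varphi(t\xi)^2\frac{dt}t$. This multiplier takes values in $[0,1]$ and decays rapidly. For $f\in H^s(\R^n)$, Calder\'on's formula
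\begin{equation}\label{cald}
f-\Psi_rf=\int_0^r\varphi_t*\varphi_t*f\,\frac{dt}t
\end{equation}
holds in $H^s$. In particular, $\Psi_r$ enlarges supports by at most $2r$. Moreover, $\|\Psi_rf\|_{L^\infty}\le Cr^{-n/2}\|f\|_{L^2}$, and $\Psi_r$ is bounded from $L^2$ to $C^2$.

In this section, $\zeta\in C_c^\infty(B_{3/2};[0,1])$ is a cutoff function with $\zeta=1$ on $B_1$. We first show that little energy is carried by small scales.

\begin{lemma}\label{lem.high}
Let $u$ be a stationary harmonic map in $B_4$ with $E:=\int_{B_4}e<\infty$. For $0<r\le1/8$ and $L\ge2$,
\[
\Big|\frac12\int\zeta e-\langle\cL u,\Psi_r(\zeta u)\rangle\Big|\le CE\Big(r+(LEr^{2s-\sd})^{1/2}+\frac1{\log L}\Big).
\]
\end{lemma}

\begin{proof}
We may assume $E>0$. We have $\frac12\int\zeta e=\langle\cL u,\zeta u\rangle$. By \eqref{cald} and Lemma \ref{lem.divcurl}, the left-hand side is at most
\[
\int_0^r\int_{B_2}|\langle\cL u,\varphi_t(\cdot-x)\rangle|\,|\varphi_t*(\zeta u)(x)|\,dx\frac{dt}t\le C\int_0^r\int_{B_2}\bar e_t\,|\varphi_t*(\zeta u)|\,dx\frac{dt}t .
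\]
Since $\varphi$ has mean zero, \eqref{b1} gives
\[
|\varphi_t*(\zeta u)|\le Ct+C\min\{1,(t^{2s}\bar e_t)^{1/2}\}.
\]
By Fubini's theorem, $\int_0^r\int_{B_2}\bar e_t\,dx\frac{dt}t\le E$. Where $t^{\sd}\bar e_t\le LE$, we have $t^{2s}\bar e_t\le LEr^{2s-\sd}$. By Theorem \ref{thm.ent}, the integral of $\bar e_t$ over the remaining set is at most $CE/\log L$.
\end{proof}

This yields a Caccioppoli inequality. For $b\in\R^N$ we write
\[
J(f,b):=\int_{\R^n}\frac{|f(y)-b|^2}{(1+|y|)^{n+2s}}\,dy .
\]
Since $K(x-y)\ge C^{-1}(1+|y|)^{-n-2s}$ for $x\in B_1$, Jensen's inequality gives
\begin{equation}\label{tail}
J(u,(u)_{B_1})\le C\int_{B_1}e .
\end{equation}

\begin{lemma}\label{lem.cacc}
For every $\delta>0$ there is $\epsilon_\delta>0$ with the following property. If $u$ is a stationary harmonic map in $B_4$ and $E:=\int_{B_4}e\le\epsilon_\delta$, then
\[
\int_{B_1}e\le\delta E+C\inf_{b\in\R^N}J(u,b),
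\]
where $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Let $b$ minimize $J(u,\cdot)$, and let $c$ be a unit vector closest to $b$. Then $J(u,c)\le4J(u,b)\le CE$ by \eqref{tail}. We split
\[
\langle\cL u,\Psi_r(\zeta u)\rangle=\langle\cL u,\Psi_r(\zeta(u-c))\rangle+\langle\cL u,c\,\Psi_r\zeta\rangle=:I_1+I_2 .
\]
By \eqref{eq.main},
\[
|I_1|\le E\,\|\Psi_r(\zeta(u-c))\|_{L^\infty}\le Cr^{-n/2}E^{3/2}.
\]
The functions $\Psi_r\zeta$ are supported in $B_2$ and bounded in $C^2$ uniformly in $r\le1/8$. Hence $|\cL\Psi_r\zeta(y)|\le C(1+|y|)^{-n-2s}$. Since $c\cdot u-1=-\frac12|u-c|^2$, we get
\[
|I_2|=\frac12\Big|\int|u-c|^2\,\cL\Psi_r\zeta\Big|\le CJ(u,b).
\]
The claim follows from Lemma \ref{lem.high} on choosing $L$ large, then $r$ small, and finally $\epsilon_\delta$ small.
\end{proof}

We will use the interior H\"older estimate for linear nonlocal equations \cite{DKP,Coz}, in the following form. There is $\alpha_0\in(0,s)$, depending only on $n,s,\Lambda$, such that every finite-energy weak solution of $\cL v=0$ in $B_1$ satisfies
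\begin{equation}\label{dkp}
\|v-b\|_{C^{\alpha_0}(B_{1/2})}\le CJ(v,b)^{1/2}\qquad\text{for all }b\in\R^N .
\end{equation}

\begin{lemma}\label{lem.decay}
There are $\theta\in(0,1/4]$ and $\epsilon_1>0$ such that every stationary harmonic map in $B_2$ with $\Theta(0,2)\le\epsilon_1$ satisfies $\Theta(0,\theta)\le\frac12\Theta(0,2)$.
\end{lemma}

\begin{proof}
Let $E:=\int_{B_2}e=2^{n-2s}\Theta(0,2)$. We may assume $0<E\le1$. Let $v$ solve $\cL v=0$ in $B_1$ with $v=u$ outside $B_1$, and put $w:=u-v$. Then $[w]_{H^s(\R^n)}^2\le CE$. By Sobolev's inequality, $\|w\|_{L^p}^2\le CE$ for $p=2n/(n-2s)$.

Let $w^i_\lambda$ be the truncation of the component $w^i$ at the levels $\pm\lambda$. Testing the equations for $u$ and $v$ with it, we obtain
\[
\int|w^i_\lambda|^2\le C[w^i_\lambda]_{H^s}^2\le C\langle\cL w^i,w^i_\lambda\rangle\le C\lambda E .
\]
On the other hand, $\int_{\{|w^i|>\lambda\}}|w^i|^2\le C\lambda^{2-p}E^{p/2}$. The choice $\lambda=E^{1/4}$ gives
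\begin{equation}\label{wsmall}
\int|w|^2\le CE^{1+\kappa},\qquad\kappa:=\tfrac14\min\{1,p-2\}.
\end{equation}

By \eqref{tail} and \eqref{wsmall}, $J(v,(u)_{B_1})\le CE$. Thus \eqref{dkp} shows that $|v(y)-v(0)|\le CE^{1/2}|y|^{\alpha_0}$ in $B_{1/2}$ and that $J(v,v(0))\le CE$. Since $\alpha_0<s$, it follows that
\[
J(u(\theta\,\cdot),v(0))=\theta^{2s}\int\frac{|u(y)-v(0)|^2}{(\theta+|y|)^{n+2s}}\,dy\le C\big(\theta^{2\alpha_0}+\theta^{-n}E^\kappa\big)E .
\]
The energy of $u(\theta\,\cdot)$ in $B_4$ is at most $\theta^{2s-n}E$. If this number is at most $\epsilon_\delta$, Lemma \ref{lem.cacc} yields
\[
\Theta(0,\theta)\le\big(\delta\theta^{2s-n}+C\theta^{2\alpha_0}+C\theta^{-n}E^\kappa\big)E .
\]
We conclude by choosing $\theta$, then $\delta$, and then $\epsilon_1$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.reg}]
Take $\epsilon=2^{2s-n}\epsilon_1$. For $x\in B_{R/2}(x_0)$ we have
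\[
\Theta(x,R/2)\le2^{n-2s}\Theta(x_0,R)\le\epsilon_1 .
\]
Iterating Lemma \ref{lem.decay}, we get $\Theta(x,(\theta/2)^jR/2)\le2^{-j}\Theta(x,R/2)$ for all $j\ge0$. This proves the first estimate in \eqref{est.main}, with $\alpha$ defined by $(\theta/2)^{2\alpha}=1/2$. Since
\[
\fint_{B_r(x)}|u-(u)_{B_r(x)}|^2\le C\,\Theta(x,r),
\]
the second estimate follows from Campanato's criterion.

Let $\Sigma$ be the set of points of $\Omega$ that have no neighbourhood in which $u\in C^\alpha$. It is relatively closed. At each $x\in\Sigma$ we have $\Theta(x,r)>\epsilon$ for all small $r$. Since $e\in L^1_{\rm loc}(\Omega)$, the set of such points is $\mathcal H^{n-2s}$-null, see \cite[Section 2.4.3]{EG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.comp}]
By covering and scaling, we may assume $B_4\Subset\Omega$ and $\Omega'=B_1$. Fatou's lemma gives $e[u]\in L^1(\Omega)$. For fixed $r\le1/8$, we have $\Psi_r(\zeta u_k)\to\Psi_r(\zeta u)$ in $C^2$, with supports in $B_2$. Therefore
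\[
\langle\cL u_k,\Psi_r(\zeta u_k)\rangle=\int u_k\cdot\cL\Psi_r(\zeta u_k)\longrightarrow\langle\cL u,\Psi_r(\zeta u)\rangle .
\]
As $r\to0$, the last expression tends to $\langle\cL u,\zeta u\rangle=\frac12\int\zeta e[u]$. We now apply Lemma \ref{lem.high} to $u_k$, and let $k\to\infty$, then $r\to0$, and then $L\to\infty$. Since $2s>\sd$, we obtain
\[
\int\zeta e[u_k]\to\int\zeta e[u].
\]
Thus the functions $u_k(x)-u_k(y)$ converge almost everywhere, and their norms in $L^2(\zeta(x)K(x-y)\,dx\,dy)$ converge to the norm of the limit. Hence they converge strongly in this space. Strong convergence allows us to pass to the limit in \eqref{eq.main} and \eqref{eq.stat}.
\end{proof}

\section{Applications to homogeneous and radial kernels}
We will use a theorem of Lewis \cite{Lew}: for $1\le p<\infty$, every $k$-dimensional subspace of $L^p$ is the range of a projection of norm at most $k^{|1/p-1/2|}$. For $p=1$ this is the Kadec--Snobar theorem.

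\begin{proof}[Proof of Theorem \ref{thm.ker}]
Let $\Gamma\subset\R^n$ be a two-dimensional subspace. It suffices to find a projection $\Pi$ onto $\Gamma$ and $c_0>0$ such that
\begin{equation}\label{trace}
\tr(P(\xi)\Pi)=2-\frac{\nabla m(\xi)\cdot\Pi\xi}{m(\xi)}\ge c_0\qquad\text{for all }\xi\ne0 .
\end{equation}
Indeed, we then have $\tr(P\Pi)\ge c_0$ for all $P\in\cP$. So no $P\in\cP$ vanishes on $\Gamma$, and $\sd\le1$.

\textbf{Homogeneous kernels.} Let $p:=2s\in[1,2)$. In polar coordinates,
\[
m(\xi)=c_s\int_{\Sp^{n-1}}|\xi\cdot\vartheta|^pa(\vartheta)\,d\vartheta=:\|\xi\|^p .
\]
The norm $\|\cdot\|$ makes $\R^n$ isometric to a subspace of $L^p$. By Lewis's theorem, there is a projection $\Pi$ onto $\Gamma$ with $\|\Pi\xi\|\le2^{1/p-1/2}\|\xi\|$. Since $|\nabla m(\xi)\cdot\eta|\le p\|\xi\|^{p-1}\|\eta\|$, the inequality \eqref{trace} holds with
\[
c_0=2-p\,2^{1/p-1/2}.
\]
This number is positive, because $p\,2^{1/p-1/2}$ is strictly increasing on $[1,2]$ and equals $2$ at $p=2$.

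\textbf{Radial kernels.} Since $m$ is radial and $n\ge3$, it is enough to compute $m$ on a three-dimensional subspace. Integrating out the other variables produces a radial kernel $K_3$ on $\R^3$ that is comparable to $|z|^{-3-2s}$. Averaging over spheres, we find
\[
m(\xi)=\int_{\R^3}\Big(1-\frac{\sin|\xi||z|}{|\xi||z|}\Big)K_3(z)\,dz,\qquad
2m(\xi)-\xi\cdot\nabla m(\xi)=\int_{\R^3}b(|\xi||z|)K_3(z)\,dz,
\]
where $b(r):=2+\cos r-3\sin r/r$. We have $b(r)>0$ for $r>0$. Indeed, the function $r-3\sin r/(2+\cos r)$ vanishes at $0$ and has derivative $(1-\cos r)^2/(2+\cos r)^2$. Hence
\[
2m-\xi\cdot\nabla m\ge C^{-1}|\xi|^{2s}\ge c_0m
\]
for some $c_0\in(0,2)$. As $\nabla m(\xi)$ is parallel to $\xi$, the inequality \eqref{trace} holds for the orthogonal projection onto $\Gamma$.

\textbf{Perturbations.} By \eqref{symb}, $P(\xi)$ depends continuously on $a$ in the stated norm, uniformly in $\xi$. The last assertion follows because $\cP$ is compact and the rank is lower semicontinuous.
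\end{proof}

\section{A kernel without compactness}
In this section $s<1/2$. For constants $A\ge1$ and $\lambda\ge2$ to be chosen, we put
\[
K(z):=|z|^{-n-2s}+A\sum_{j\in\mathbb Z}\lambda^{-2sj}G_{\lambda^j}(z).
\]
The coefficient $a(z)=|z|^{n+2s}K(z)$ is radial, positive and smooth away from the origin, and $a(\lambda z)=a(z)$. Hence \eqref{cond.a} holds for some $\Lambda$. Integrating out $z_2,\dots,z_n$ gives the one-dimensional kernel
\[
k(z)=c_{n,s}|z|^{-1-2s}+A\sum_{j\in\mathbb Z}\lambda^{-2sj}G_{\lambda^j}(z),
\]
where the Gaussians are now one-dimensional.

The Gaussian term prevents a loop in $\Sp^1$ from collapsing. We exploit this by minimizing in a weak homotopy class, as is done for Ginzburg--Landau energies in \cite{RS}. For an $L$-periodic map $v:\R\to\Sp^1\subset\mathbb C$, let
\[
\cF(v):=\int_0^L\!\!\int_\R|v(x+z)-v(x)|^2k(z)\,dz\,dx .
\]

\begin{lemma}\label{lem.kink}
There are $A,\lambda,R$ and $C_1$ with the following property. For every $L\ge R$ there is an $L$-periodic stationary harmonic map $v_L:\R\to\Sp^1$ for the kernel $k$, with essential oscillation at least $1$ and
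\[
C_1^{-1}\le\cF(v_L)\le C_1 .
\]
\end{lemma}

\begin{proof}
In this proof, $C$ depends only on $n$ and $s$, and $L\ge R\ge1$. Let $\cF_1$ be defined like $\cF$, with $G_1$ in place of $k$. Then $A\cF_1\le\cF$. For $\tilde v:=G_{1/2}*v$, we have
\[
1-|\tilde v(x)|^2=\frac12\iint|v(y)-v(y')|^2G_{1/2}(x-y)G_{1/2}(x-y')\,dy\,dy'\le C\cF_1(v).
\]
Here we used periodicity and the bound $G_{1/2}(x-y)G_{1/2}(x-y')\le CG_1(y-y')G_1(x-\frac{y+y'}2)$. Fix $\epsilon_0>0$ such that $\cF_1(v)\le\epsilon_0$ implies $|\tilde v|\ge1/2$. We consider the class $\mathcal A$ of $L$-periodic maps $v:\R\to\Sp^1$ with
\[
\cF(v)<\infty,\qquad\cF_1(v)\le\epsilon_0,\qquad\deg\big(\tilde v/|\tilde v|\big)=1\text{ on }\R/L\mathbb Z .
\]

Let $v_0$ equal $\exp(2\pi ix/R)$ on $[0,R]$ and $1$ on $[R,L]$. Then
\[
\int_0^L|v_0(x+z)-v_0(x)|^2dx\le C\min\{z^2/R,R\}.
\]
We use the first bound for the Gaussians with $j\le0$ and the second for those with $j\ge1$. This gives
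\[
\cF(v_0)\le CR^{1-2s}+CA\big(R^{-1}+R\lambda^{-2s}\big).
\]
Choosing $R$ large, and then $A$ and $\lambda$ large, we obtain $\cF(v_0)<A\epsilon_0$ for all $L\ge R$. We may also assume $|\tilde v_0-v_0|\le C/R<1$, so that $v_0\in\mathcal A$.

If $v_k\to v$ in $L^2(0,L)$, then $\cF_1(v_k)\to\cF_1(v)$ and $\tilde v_k\to\tilde v$ uniformly. By the compact embedding of $H^s$ in $L^2$ and Fatou's lemma, $\cF$ has a minimizer $v=v_L$ in $\mathcal A$. It satisfies
\[
\cF_1(v)\le\cF(v_0)/A<\epsilon_0 .
\]
Hence $\mathcal A$ contains all finite-energy $L$-periodic maps into $\Sp^1$ that are sufficiently close to $v$ in $L^2$. Consequently $v$ is critical under periodic variations of the target and of the domain. The first variation along a compactly supported field equals the first variation of $\cF$ along its periodization. Therefore $v$ is a stationary harmonic map in $\R$.

Since $\tilde v$ has degree one and $|\tilde v|\ge1/2$, it takes two values at distance at least $1$. Thus $v$ has essential oscillation at least $1$. Moreover, let $\bar v$ be the mean of $v$ and $p=2/(1-2s)$. H\"older's inequality and the scale-invariant Sobolev--Poincar\'e inequality on $(0,L)$ give
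\[
\tfrac12\le\|\tilde v-\bar v\|_{L^\infty}\le C\|v-\bar v\|_{L^p(0,L)}\le C\cF(v)^{1/2}.
\]
Together with $\cF(v)<A\epsilon_0$, this proves the energy bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ex}]
We first check that $x\mapsto v_L(x_1)$ is a stationary harmonic map in $\R^n$ for $K$. Tangent test fields have the form $i\varphi u$, so weak harmonicity is equivalent to \eqref{cons} for bounded, compactly supported $\varphi\in H^s$. In \eqref{cons} and \eqref{eq.stat}, we restrict the integration to $|x_1-y_1|>\eta$ and integrate out the other variables. Writing $z=(z_1,z')$, we have
\[
\int K\,dz'=k,\qquad\int\partial_1K\,dz'=k',\qquad\int\partial_iK\,dz'=0\quad\text{for }i\ge2 .
\]
Letting $\eta\to0$, we obtain the one-dimensional identities with test functions $\int\varphi\,dx'$ and $\int X_1\,dx'$. These hold by Lemma \ref{lem.kink}. The equations are preserved by the inclusion $\Sp^1\subset\Sp^{N-1}$.

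Given $\delta>0$, we define, for large $j$,
\[
L_j:=\frac{C_1}\delta\lambda^{2sj},\qquad u_j(x):=v_{L_j}(\lambda^jx_1).
\]
Since $a(\lambda z)=a(z)$, each $u_j$ is a stationary harmonic map for the same kernel $K$. Its period in $x_1$ is
\[
p_j=L_j\lambda^{-j}=\frac{C_1}{\delta}\lambda^{(2s-1)j},
\]
which tends to zero because $s<1/2$. This proves (2).

The mean of $e[u_j]$ over a period is
\[
\frac{\lambda^{2sj}\cF(v_{L_j})}{L_j}\in[\delta C_1^{-2},\delta].
\]
Along a subsequence, therefore, $e[u_j]\,dx\rightharpoonup\gamma\,dx$ for some $\gamma\in(0,\delta]$. By the Poincar\'e inequality, the mean square oscillation of $u_j$ over a period is at most $C\delta p_j^{2s}$. Hence a further subsequence converges to a constant in $L^2_{\rm loc}$ and almost everywhere. This proves (1) and completes the proof.
\end{proof}

\begin{thebibliography}{DGPR26}

\bibitem[ADHR19]{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, \emph{Geom. Funct. Anal.} 29 (2019).

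\bibitem[ASW21]{ASW} R. Ayoush, D. Stolyarov and M. Wojciechowski, Sobolev martingales, \emph{Rev. Mat. Iberoam.} 37 (2021).

\bibitem[CS07]{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem[Coz17]{Coz} M. Cozzi, Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes, \emph{J. Funct. Anal.} 272 (2017).

\bibitem[DLR11]{DLR} F. Da Lio and T. Rivi\`ere, Three-term commutator estimates and the regularity of $1/2$-harmonic maps into spheres, \emph{Anal. PDE} 4 (2011).

\bibitem[DDG18]{DDG} G. De Philippis, A. De Rosa and F. Ghiraldin, Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem[DGPR26]{DGPR} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.

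\bibitem[DKP16]{DKP} A. Di Castro, T. Kuusi and G. Palatucci, Local behavior of fractional $p$-minimizers, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016).

\bibitem[Eva91]{Eva} L. C. Evans, Partial regularity for stationary harmonic maps into spheres, \emph{Arch. Rational Mech. Anal.} 116 (1991).

\bibitem[EG92]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem[FT26]{FT} B. Firester and R. Tsiamis, The anisotropic Michael--Simon inequality, arXiv:2608.31164.

\bibitem[GR26]{GR} L. Gennaioli and F. Rindler, Concentration phenomena and the Vanishing Mass Conjecture, arXiv:2608.20899.

\bibitem[Ham93]{Ham} R. S. Hamilton, A matrix Harnack estimate for the heat equation, \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem[H\'el90]{Hel} F. H\'elein, R\'egularit\'e des applications faiblement harmoniques entre une surface et une sph\`ere, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 311 (1990).

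\bibitem[KNS26]{KNS} K. Kim, S. Nowak and Y. Sire, Fine regularity of fractional harmonic maps and applications, arXiv:2602.15715.

\bibitem[Lew78]{Lew} D. R. Lewis, Finite dimensional subspaces of $L_p$, \emph{Studia Math.} 63 (1978), 207--212.

\bibitem[MS18]{MaS} K. Mazowiecka and A. Schikorra, Fractional div-curl quantities and applications to nonlocal geometric equations, \emph{J. Funct. Anal.} 275 (2018).

\bibitem[MPS21]{MPS} V. Millot, M. Pegon and A. Schikorra, Partial regularity for fractional harmonic maps into spheres, \emph{Arch. Ration. Mech. Anal.} 242 (2021).

\bibitem[MS15]{MS} V. Millot and Y. Sire, On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into spheres, \emph{Arch. Ration. Mech. Anal.} 215 (2015).

\bibitem[MSW19]{MSW} V. Millot, Y. Sire and K. Wang, Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces, \emph{Arch. Ration. Mech. Anal.} 231 (2019).

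\bibitem[RS96]{RS} J. Rubinstein and P. Sternberg, Homotopy classification of minimizers of the Ginzburg--Landau energy and the existence of permanent currents, \emph{Comm. Math. Phys.} 179 (1996).

\end{thebibliography}

\end{document}
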